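\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}

\begin{document}

\title{On large arcs in planes of odd order and the length of MDS codes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
When $q$ is an odd square, $PG(2,q)$ contains complete arcs of size $q-\sqrt q+1$, found by Kestenband. An old conjecture asserts that for $q\neq 9$ every larger arc lies on a conic. In this paper, we prove the conjecture for all sufficiently large $q$. More generally, we show that there is an absolute constant $c>0$ such that, for every odd $q$, an arc with more than $q+1-cq^{2/3}$ points is contained in a conic or in a Kestenband arc. As an application, we prove the MDS conjecture for odd $q$ in all dimensions $k\le cq^{2/3}$. In fixed characteristic, the range known before was $k=O(\sqrt q)$.
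\end{abstract}

\section{Introduction}
Throughout, $q=p^h$ is a power of an odd prime $p$. When $q$ is a square, we put $\sigma=\sqrt q$. Varieties are taken over $\overline{\F}_q$, and ``rational'' means defined over $\F_q$. If $\rho=p^i$ with $i\in\Z$, then $x^{(\rho)}$ is obtained from a vector, matrix or point $x$ by raising every entry to the power $\rho$. We use the same notation for sets of points.

Most of the paper is devoted to the classification of large arcs in $PG(2,q)$. In the last section, we pass to higher dimensions and to MDS codes. Section 1.3 explains how the method is related to the problem of directions.

\subsection{Large arcs in a Galois plane}
An {\em arc} in $PG(2,q)$ is a set of points, no three of them collinear. It is {\em complete} if no larger arc contains it. Since $q$ is odd, an arc has at most $q+1$ points, and Segre \cite{S55} proved that the arcs of size $q+1$ are the conics. He then asked for the size $m'(2,q)$ of the second largest complete arc, and showed that $m'(2,q)\le q-\sqrt q/4+7/4$ \cite{S67}. For non-squares, this was improved by Voloch.

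\begin{thm}[\cite{V90,V91}]\label{voloch}
If $q$ is prime, then $m'(2,q)\le \frac{44}{45}q+\frac89$. If $h\ge3$ is odd, then $m'(2,q)\le q-\frac14\sqrt{pq}+\frac{29}{16}p+1$.
\end{thm}

For squares there is a large example. A matrix $M$ over $\F_q$ is {\em Hermitian} if $M^T=M^{(\sigma)}$. Let $M_1,M_2$ be $3\times3$ Hermitian matrices such that every nontrivial $\F_\sigma$-linear combination of them is nonsingular. Kestenband \cite{K} showed that
\begin{equation}\label{kest}
\cK=\big\{x\in PG(2,q): x^{(\sigma)}\cdot M_1x=x^{(\sigma)}\cdot M_2x=0\big\}
\end{equation}
is an arc of size $q-\sqrt q+1$. We call $\cK$ a {\em Kestenband arc}. Such arcs exist for every odd square $q$, and they are complete; see \cite{BS,FHT}.

A long-standing conjecture, recorded in \cite{BL}, states that $m'(2,q)=q-\sqrt q+1$ for every odd square $q\ne9$. Hirschfeld and Korchm\'aros \cite{HK} proved that $m'(2,q)\le q-\sqrt q/2+5$ for $p\ge5$. To our knowledge, the closest result is due to Ball and Lavrauw.

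\begin{thm}[\cite{BL}]\label{bl}
If $q$ is an odd square, then every arc in $PG(2,q)$ of size at least $q-\sqrt q+\sqrt q/p+3$ is contained in a conic.
\end{thm}

Our first main result describes all arcs in a range that extends well below $q-\sqrt q$.

\begin{thm}\label{main}
There is an absolute constant $c>0$ with the following property. If $q$ is odd and $A\subset PG(2,q)$ is an arc with $|A|>q+1-cq^{2/3}$, then either $A$ is contained in a conic, or $q$ is a square and $A$ is contained in a Kestenband arc.
\end{thm}

\begin{cor}\label{second}
If $q$ is a sufficiently large odd square, then $m'(2,q)=q-\sqrt q+1$, and the complete arcs of this size are exactly the Kestenband arcs.
\end{cor}

We have not computed $c$, so finitely many cases of the conjecture remain open. For large non-squares $q$, Theorem \ref{main} improves Theorem \ref{voloch} whenever $h\ge5$. We claim no improvement for $h=1$ or $h=3$.

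\subsection{The MDS conjecture}
An {\em arc} in $PG(k-1,q)$ is a set of at least $k$ points, no $k$ of them on a hyperplane. Arcs of size $n$ correspond to linear MDS codes of length $n$ and dimension $k$. The standard example is the normal rational curve, which has $q+1$ points and gives the doubly extended Reed--Solomon code. For odd $q$, the MDS conjecture states that $n\le q+1$ whenever $2\le k\le q$.

Ball \cite{B} proved the conjecture for $k\le p$, and Ball and De Beule \cite{BD} for $k\le 2p-2$. By projecting to the plane (see for example \cite{KM}), Theorems \ref{voloch} and \ref{bl} give it for $k$ up to about $\frac14\sqrt{pq}$ and $\sqrt q-\sqrt q/p$, respectively. For fixed $p$, all of these ranges are $O(\sqrt q)$, and Kestenband arcs prevent the direct projection argument from going further when $q$ is a square. We will show that they cannot occur as projections of a large arc. This leads to our second main result.

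\begin{thm}\label{mds}
There is an absolute constant $c>0$ with the following property. If $q\ge5$ is odd and $k\ge4$, then every arc in $PG(k-1,q)$ with more than $q+k-2-cq^{2/3}$ points lies on a normal rational curve.
\end{thm}

Since the cases $k=2,3$ are classical, we obtain the following.

\begin{cor}
If $q$ is odd and $2\le k\le cq^{2/3}$, then a linear MDS code of dimension $k$ over $\F_q$ has length at most $q+1$. In case of equality, it is equivalent to a doubly extended Reed--Solomon code.
\end{cor}

\subsection{Connection with the problem of directions}
To count the directions determined by fewer than $q$ points, Sz\H{o}nyi \cite{Sz} multiplied the R\'edei polynomial by a complementary factor, so that the product is $x^q-x$. Di Benedetto, Solymosi and White \cite{BSW} applied this to Cartesian products over $\F_p$, and Yip \cite{Yip} over $\F_q$. In \cite{Yip}, one differentiates the resulting identity and compares degrees. The outcome is either the desired bound, or a polynomial that must be a $p$-th power.

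Our argument has a similar shape, and most of our work goes into the second outcome. For an arc, the complementary factors describe the tangents, and their squares fit together to form Segre's envelope (Section 2). Differentiating along the envelope shows that its osculating conics have coefficients which are $r$-th powers, for a large power $r$ of $p$ (Section 3). The use of the St\"ohr--Voloch theorem for conics at this point is due to Voloch \cite{V90,V91} and to Hirschfeld and Korchm\'aros \cite{HK}.

The new step is to extract these $r$-th roots. This gives a family of conics of small degree, from which we construct a surface of bounded degree in $\PP^2\times\PP^2$ containing many points $(x,x^{(\rho)})$ with $x\in A$ (Section 4). The rationality of $A$ then forces $\rho=\sqrt q$ and produces two Hermitian equations (Section 5). Theorem \ref{mds} is proved in Section 6.

\section{The R\'edei polynomial of an arc}

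In Sections 2--5, $A$ is an arc of size $n=q+2-t>q+1-cq^{2/3}$ which is not contained in a conic, and $c$ is sufficiently small. All implied constants are absolute, and in particular independent of $c$. By Segre's theorem $t\ge2$, so
\[
q>c^{-3/2},\qquad t\le 2cq^{2/3}.
\]
Thus $q$ is large and $t/q$ is small. A {\em tangent} is a line meeting $A$ in exactly one point. Each point of $A$ lies on $t$ tangents.

\subsection{Complementary factors and the envelope}
Fix a coordinate vector in $\F_q^3$ for each $x\in A$, and let $x^\perp$ be the line $x\cdot X=0$ of the dual plane. The homogeneous {\em R\'edei polynomial} of $A$ is
\[
R(X)=\prod_{x\in A}x\cdot X.
\]
The role of $x^q-x$ is played by the vector $W=X\times X^{(q)}$. On $x^\perp$, the vector $W$ is $x$ times a binary form of degree $q+1$ whose zeros are the rational points. On the same line, $\nabla R$ is $x$ times a binary form of degree $n-1$ whose zeros are the secants through $x$. Hence
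\begin{equation}\label{comp}
W=f_x\,\nabla R\quad\text{on }x^\perp,
\end{equation}
where the complementary factor $f_x$ has degree $t$ and has simple zeros at the tangents through $x$.

The next lemma is due to Segre \cite{S67}. We give a short proof using \eqref{comp}.

\begin{lem}\label{envelope}
There is a form $\Phi$ of degree $2t$ over $\F_q$ whose restriction to $x^\perp$ is $f_x^2$ for each $x\in A$. It is not a square over $\overline{\F}_q$.
\end{lem}

\begin{proof}
Let $x,y\in A$ be distinct. A rational change of coordinates multiplies all the complementary factors by the same constant. So, to compare $f_x$ and $f_y$, we may assume that $x\cdot X=X_1$ and $y\cdot X=X_2$. Write $R=X_1X_2R_0$. Since
\[
W_1=X_2X_0^q-X_0X_2^q,\qquad W_2=X_0X_1^q-X_1X_0^q,
\]
at $(1,0,0)$ we have $f_x=1/R_0$ and $f_y=-1/R_0$. Thus $f_x=-f_y\ne0$ at $x^\perp\cap y^\perp$.

The curve $R=0$ has only nodes, so the forms $f_x^2$ glue to a section of $\cO(2t)$ on it. This section extends to the plane, because $H^1(\PP^2,\cO(j))=0$ for all $j$. If $\Phi=G^2$, then $G=\pm f_x$ on each $x^\perp$, and any two of these signs are opposite. This is impossible since $n\ge3$.
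\end{proof}

Some irreducible factor of $\Phi$ therefore has odd multiplicity. That multiplicity is $1$, since the zeros of $f_x^2$ are double. Let $\Gamma$ be the corresponding curve, and let $d\le2t$ be its degree.

For $x\in A$, let $E_x$ be the set of points of $\Gamma\cap x^\perp$ at which $\nabla\Phi\ne0$. Each such point is a smooth rational point of $\Gamma$, at which $x^\perp$ has intersection multiplicity exactly $2$ with $\Gamma$. The sets $E_x$ are pairwise disjoint. Put
\[
A'=\{x\in A:|E_x|\ge d/4\}.
\]

\begin{lem}\label{component}
We have $\sum_{x\in A}|E_x|\ge(n-4t)d/2$ and $|A'|\ge n-8t$. Moreover, $\Gamma$ is defined over $\F_q$ and $d\ge3$.
\end{lem}

\begin{proof}
The curve $\Gamma$ has at most $d^2$ singular points, and it meets the other components of $\Phi=0$ in at most $d(2t-d)$ points. So $\nabla\Phi$ vanishes at no more than $2td$ points of $\Gamma$. Each of these lies on at most one line $x^\perp$, and contributes at most $2$ to its intersection with $\Gamma$. Hence
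\[
\sum_{x\in A}\big(d-2|E_x|\big)\le4td.
\]
The terms are non-negative, and both inequalities follow. Since $\Gamma$ contains a smooth rational point of $\Phi=0$, it equals its conjugates over $\F_q$.

Clearly $d\ge2$. If $d=2$, then at least $n-4t$ points of $A$ lie on the conic $C$ dual to $\Gamma$. A point of $A\setminus C$ lies on at least $(q-1)/2$ lines that contain two rational points of $C$, and one of each such pair is outside $A$. Then $(q-1)/2\le q+1-(n-4t)<5t$, a contradiction.
\end{proof}

\subsection{Kestenband arcs}
We record some properties of the arc \eqref{kest}. The binary cubic $\det(s_1M_1+s_2M_2)$ is irreducible over $\F_\sigma$, and so also over $\F_q$. Hence $M_1^{-1}M_2$ has three distinct eigenvalues, and its eigenvectors give non-collinear points $e_1,e_2,e_3$ which are conjugate over $\F_q$. By conjugation, no rational line contains any $e_i$, and no line $e_ie_j$ contains a rational point.

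Put $\beta(x)=M_1x\times M_2x$. Writing $x$ in the basis of eigenvectors, we see that the entries of $\beta$ form a basis of the quadratic forms vanishing at $e_1,e_2,e_3$. In particular, $\beta$ vanishes at no rational point, and as projective points
\begin{equation}\label{cremona}
x^{(\sigma)}=\beta(x)\quad\text{for }x\in\cK.
\end{equation}

\begin{lem}\label{kprop}
A curve of degree $j\le\sigma$ contains at most $j(\sigma+1)$ points of $\cK$. A rational point $z\notin\cK$ lies on at most $2(\sigma+1)$ tangents to $\cK$.
\end{lem}

\begin{proof}
The first claim is B\'ezout's theorem, since $\cK$ lies on a smooth curve of degree $\sigma+1$. For the second, let $x\in\cK$. As $\beta(x)\ne0$, the $\sigma+1$ Hermitian curves of the pencil have distinct tangent lines at $x$. Each of these lines meets its curve in no other rational point, so they are all the $\sigma+1$ tangents to $\cK$ at $x$. Thus, if $xz$ is a tangent, then $x$ lies on one of the $\sigma+1$ polar lines of $z$. Each polar line contains at most two points of $\cK$.
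\end{proof}

\section{Osculating conics of the envelope}

Let $Y$ be the normalization of $\Gamma$ and let $g$ be its genus, so that $2g-2\le d(d-3)$. Each $P\in Y$ gives a point of the dual plane, that is, a line $L_P$ of the original plane. We regard the sets $E_x$ as subsets of $Y$.

Recall that the {\em orders} at $P$ of a linear system of projective dimension $s$ are the $s+1$ possible multiplicities $j_0(P)<\dots<j_s(P)$ of its members at $P$. Their values at a general point are denoted by $\varepsilon_0<\dots<\varepsilon_s$. We need the following part of the theory of St\"ohr and Voloch.

\begin{thm}[Corollary 1.9 and Theorem 2.13 in \cite{SV}]\label{sv}
Consider a base-point-free linear system on $Y$ of projective dimension $s$ and degree $\delta$, defined over $\F_q$.
\begin{enumerate}
\item We have $\varepsilon_i\le j_i(P)$ for all $i$ and $P$. If $p\nmid\binom{\varepsilon_i}{\mu}$, then $\mu$ is one of $\varepsilon_0,\dots,\varepsilon_s$.
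\item There is a subsequence $\nu_0,\dots,\nu_{s-1}$ of $\varepsilon_0,\dots,\varepsilon_s$ such that
\[
s\,|Y(\F_q)|\le(\nu_0+\dots+\nu_{s-1})(2g-2)+(q+s)\delta.
\]
\end{enumerate}
\end{thm}

By the {\em degree} of a morphism from $Y$ to a projective space, we mean the degree of the pullback of $\cO(1)$.

\begin{prop}\label{conics}
We have $d^2\ge q/6$. There are a power $r$ of $p$ and a nonconstant morphism $\kappa$ from $Y$ to the space $\PP^5$ of conics, of degree $D\le60d^3/q$, with the following property. For $x\in A$ and $P\in E_x$, the conic $\kappa(P)$ is smooth and contains $x^{(1/r)}$.
\end{prop}

\begin{proof}
The conics of the dual plane cut out a system on $Y$ with $s=5$ and $\delta=2d$. At a point of $E_x$, lines have orders $0,1,2$, so pairs of lines have orders $0,1,2,3,4$. The general orders for conics are therefore $0,1,2,3,4,r$ for some $r\le2d$. By Theorem \ref{sv} and Lemma \ref{component},
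\[
\tfrac52(n-4t)d\le(10+r)d^2+2d(q+5).
\]
Thus $rd\ge q/2-O(t)\ge q/3$. It follows that $d^2\ge q/6$ and $r\ge q/(6t)>8$.

If $r$ were not a power of $p$, Lucas's theorem would give $0<\mu<r$ with $p\nmid\binom r\mu$. Then both $\mu$ and $r-\mu$ would be at most $4$, which is impossible. So $r$ is a power of $p$.

Let $F$ be the function field of $Y$, and let $m_0,\dots,m_5\in F$ be the monomials of degree at most $2$ in affine coordinates. The Hasse derivatives $\partial^{(j)}$, $0\le j<r$, with respect to a separating variable form an $F$-basis of the $F^r$-linear maps $F\to F$. The matrix $(\partial^{(j)}m_i)_{j<r}$ has rank $5$. Hence, as in \cite{GV}, there is a nontrivial relation
\[
z_0^rm_0+\dots+z_5^rm_5=0,\qquad z_i\in F.
\]
Differentiating it, we see that $(z_i^r)$ is proportional to the vector of signed $5\times5$ minors of $(\partial^{(j)}m_i)_{j\le4}$. These minors are Wronskians. They are regular sections of a line bundle of degree $5\cdot2d+10(2g-2)\le10d^2$. So the morphism $z=(z_0:\dots:z_5)$ has degree at most $10d^2/r\le30d^3/q$.

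View $z$ as a symmetric matrix and let $\kappa$ be its adjugate. At $P\in E_x$, the minors do not all vanish, and $z(P)^{(r)}$ is the conic having contact at least $5$ with $\Gamma$ at $P$. It is not a pair of lines, so it is smooth and tangent to $x^\perp$. Its dual conic $\kappa(P)^{(r)}$ therefore contains $x$. This also shows that $\kappa$ is well defined, and its degree is at most twice that of $z$. If $\kappa$ were constant, then $z$ would be constant and $\Gamma$ would lie on a conic.
\end{proof}

Put $w=\lceil D/d\rceil$. Since $\sqrt{q/6}\le d\le4cq^{2/3}$, we have $w=O(d^2/q)$, and hence
\begin{equation}\label{room}
wd=O(c^3q),\qquad w^2=O(c^3d).
\end{equation}
These two estimates are the source of the exponent $2/3$.

\begin{lem}\label{curves}
A plane curve of degree $j<d/4$ contains at most $4jd$ points of $A'$. The same holds for $A'^{(\rho)}$, where $\rho=p^i$ and $i\in\Z$.
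\end{lem}

\begin{proof}
Let $\lambda$ be a vector of coordinate functions of $\Gamma$, and let $\gamma=\lambda\times\lambda'$ be the Gauss map. It has degree at most $d(d-1)$, and it sends $E_x$ to $x$. The general orders for lines are $0,1,2$ and $p$ is odd, so
\[
\gamma\times\gamma'=\det(\lambda,\lambda',\lambda'')\lambda\ne0.
\]
Thus $\gamma$ is separable and $\lambda$ can be recovered as the Gauss map of $\gamma(Y)$. So $\gamma$ is birational onto its image.

The curve $\gamma(Y)$ has multiplicity at least $d/4$ at each point of $A'$, so its degree is at least $d/4$. A curve $C$ of degree $j<d/4$ does not contain it, and therefore $\sum_{x\in A'\cap C}|E_x|\le jd^2$. This proves the first claim. For the second, apply the first to $C^{(1/\rho)}$.
\end{proof}

\section{A surface of bounded degree attached to the arc}

In this section we work in $\PP^2\times\PP^2$, with points $(x,b)$, projections $\pi_1,\pi_2$, and hyperplane classes $H_1,H_2$. The {\em multidegree} of a surface $\cB$ is
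\[
(H_1^2\cdot\cB,\ H_1H_2\cdot\cB,\ H_2^2\cdot\cB).
\]

\subsection{A hypersurface with points of high multiplicity}

\begin{lem}\label{theta}
There is a nonzero form $\Theta(x,b)$ of bidegree $(D,2d)$ which has multiplicity at least $d/4$ at $(x,x^{(1/r)})$ for each $x\in A'$. For general $x$, the curve $\Theta(x,\cdot)=0$ is the union of $d$ distinct smooth conics, namely the $\kappa(P)$ with $x\in L_P$.
\end{lem}

\begin{proof}
The variety $\{(P,x,b):x\in L_P\}$ is finite and flat of degree $d$ over $\PP^2\times\PP^2$. Let $\Theta$ be the norm of the equation of $\kappa(P)$ evaluated at $b$. Its divisor is the pushforward of
\[
\{(P,x,b)\in Y\times\PP^2\times\PP^2:x\in L_P,\ b\in\kappa(P)\},
\]
which has class $DH_1+2dH_2$. Over the completed local ring at $(x,b)$, the norm is a product of one factor for each $P$ with $x\in L_P$. The factor is a non-unit if $b\in\kappa(P)$. So the first claim follows from Proposition \ref{conics}.

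A general $x$ lies on $d$ distinct lines $L_P$, whose conics are smooth. Since $\kappa$ is nonconstant, the pairs $P,P'$ with $\kappa(P)=\kappa(P')$ form a family of dimension at most one. A general $x$ is not the intersection point of two distinct lines $L_P,L_{P'}$ from this family.
\end{proof}

The next proof uses the chain of multiplicity loci familiar from the zero estimates of Philippon \cite{P} and the product theorem of Faltings \cite{Fa}.

\begin{lem}\label{surface}
There are an absolute constant $c_1>0$, independent of $c$, a set $A''\subset A'$ with $|A''|\ge c_1q$, and an irreducible surface $\cB$ in the zero set of $\Theta$, such that:
\begin{enumerate}
\item $(x,x^{(1/r)})\in\cB$ for each $x\in A''$.
\item Both projections $\cB\to\PP^2$ are surjective and have degree less than $d$.
\end{enumerate}
\end{lem}

\begin{proof}
We measure degrees by the very ample class $\cL=wH_1+H_2$, for which $\cL^4=6w^2$. Choose a chart $\mathbb A^2\times\mathbb A^2$ over $\overline{\F}_q$ containing all the points $\xi_x=(x,x^{(1/r)})$, $x\in A'$. In this chart, $\Theta$ and its Hasse derivatives are polynomials which define sections of $2d\cL$.

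Put $\epsilon=\lfloor d/20\rfloor$. For $1\le i\le5$, let $Z_i$ be the set of points of the chart where $\Theta$ has multiplicity at least $i\epsilon$. It is the common zero set of the space $\Lambda_i$ spanned by the derivatives of order less than $i\epsilon$. Every member of $\Lambda_i$ has multiplicity at least $\epsilon$ along $Z_{i+1}$.

Each $\xi_x$ lies in $Z_5$, so there is a chain $\xi_x\in V_5\subset\dots\subset V_1$ with $V_i$ an irreducible component of $Z_i$. Since $\dim V_1\le3$, two consecutive terms are equal. Thus the points $\xi_x$ are covered by the family $\mathcal V$ of varieties that are components of both $Z_i$ and $Z_{i+1}$ for some $i\le4$. We replace these varieties by their closures.

Fix $i$ and a codimension $s$. Intersect $\PP^2\times\PP^2$ successively with $s$ general members of $\Lambda_i$, discarding before each step the components on which all of $\Lambda_i$ vanishes. The resulting effective cycle has degree at most $(2d)^s\cdot6w^2$. Let $V$ be a common component of $Z_i$ and $Z_{i+1}$ of codimension $s$. No component strictly containing $V$ is discarded, so $V$ is a proper component of the intersection. Its multiplicity in the cycle is at least $\epsilon^s$ by \cite[Corollary 12.4]{Fu}. Summing over $i$ and $s$, we get
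\[
\sum_{V\in\mathcal V}\deg_{\cL}V=O(w^2).
\]

If $\pi_1(V)$ is a curve of degree $j$, then $\deg_\cL V\ge wj$. If $\pi_1(V)=\PP^2$, then $\deg_\cL V\ge w^2$. So the members with $\pi_1(V)\ne\PP^2$ project into a curve of degree $O(w)$ together with $O(w^2)$ points. By Lemma \ref{curves} and \eqref{room}, they account for $O(c^3q)$ points of $A'$. There are $O(1)$ other members, and one of them, say $\cB$, contains at least $c_1q$ of the points $\xi_x$.

For general $x$, each point of $\cB$ over $x$ is a singular point of the reduced curve $\Theta(x,\cdot)=0$. So $\cB$ is a surface. If $\pi_2(\cB)$ were a point or a curve, then it would lie in a curve of degree $O(w)$ containing $A''^{(1/r)}$, contrary to Lemma \ref{curves} and \eqref{room}. Finally, both projections have degree at most $\deg_\cL\cB=O(w^2)$, which is less than $d$ by \eqref{room}.
\end{proof}

\subsection{The images of lines}
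Define
\[
\cI=\{(P,x,b):(x,b)\in\cB,\ x\in L_P\},\qquad \cJ=\{(P,b):b\in\kappa(P)\}.
\]
The surface $\cJ$ is irreducible, since it is a family of conics over $Y$ with smooth general member.

\begin{lem}\label{allconics}
The surface $\cI$ is irreducible, and $(P,x,b)\mapsto(P,b)$ is a surjective and generically injective map from $\cI$ to $\cJ$.
\end{lem}

\begin{proof}
The cover $\{(P,x):x\in L_P\}\to\PP^2$ is separable of degree $d$. Its Galois group $G$ is $2$-transitive, because the triples $(P,P',x)$ with $L_P\ne L_{P'}$ and $x\in L_P\cap L_{P'}$ form an irreducible variety, birational to $Y\times Y$. So the permutation character is $1+\chi$ with $\chi$ irreducible of degree $d-1$. If a subgroup has index less than $d$, then $\chi$ cannot occur in the action on its cosets. By Frobenius reciprocity, such a subgroup is transitive.

Since $\pi_1:\cB\to\PP^2$ has degree less than $d$, the cover remains irreducible over the function field of $\cB$. As $\cI$ is finite and flat over $\cB$, it is irreducible. Since $\Theta$ vanishes on $\cB$, the closed subset of $\cI$ where $b\in\kappa(P)$ maps onto $\cB$. It is therefore all of $\cI$. The resulting map $\cI\to\cJ$ is generically finite because $\pi_2$ is, so it is surjective.

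Suppose it is not generically injective, and take a general $(x,b)\in\cB$. Then each of the $d$ distinct lines $L_P$ through $x$ contains a point $x'\ne x$ with $(x',b)\in\cB$. These $d$ points are distinct, while $\pi_2$ has degree less than $d$ on $\cB$, a contradiction.
\end{proof}

We now remove any Frobenius factor from the two projections. If the affine coordinates of $x$, or of $b$, are all $p$-th powers in the function field of $\cB$, replace them by their $p$-th roots. This process stops after finitely many steps. We then apply a common power of Frobenius to both factors, to restore the first one.

The total effect is to replace $\cB$ by its image under $(x,b)\mapsto(x,b^{(p^i)})$ for some $i\in\Z$. We make the same substitution in $\cI$, in $\cJ$ and in the sets $\kappa(P)$, and keep the notation. The substitution is a homeomorphism that takes conics to conics, so Lemma \ref{allconics} remains true. Now neither $d\pi_1$ nor $d\pi_2$ vanishes identically on $\cB$. Since the points of $A$ are rational, there is $\rho\in\{1,p,\dots,q/p\}$ such that
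\begin{equation}\label{rho}
(x,x^{(\rho)})\in\cB\ \text{ for }x\in A'',\qquad x^{(\rho)}\in\kappa(P)\ \text{ for }x\in A,\ P\in E_x.
\end{equation}

\begin{prop}\label{bounded}
For general $P\in Y$, the pullback $C_P$ of $L_P$ to $\cB$ is irreducible and generically reduced, and $\pi_2$ maps it birationally onto the smooth conic $\kappa(P)$. The multidegree of $\cB$ is $(a,2,a')$, where $a,a'\ge1$ and $aa'\le4$.
\end{prop}

\begin{proof}
The curve $C_P$ is the fibre of $\cI$ over $P$. By Lemma \ref{allconics}, for general $P$ it is irreducible and maps generically injectively onto $\kappa(P)$.

Let $T$ be the tangent plane of $\cB$ at a general point $(x,b)$. For a line $L$ through $x$, let $T_L\subset T$ be the inverse image of its tangent direction under $d\pi_1$. We claim that, for all but at most one $L$, the space $T_L$ is one-dimensional and $d\pi_2$ is injective on it. If $d\pi_1$ has rank $2$, this holds because $d\pi_2\ne0$. If it has rank $1$, then $T_L=\ker d\pi_1$ for all but one $L$, and $\ker d\pi_1\cap\ker d\pi_2=0$.

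There are $d\ge3$ lines $L_P$ through $x$, and $\cI$ is irreducible. So this open condition holds at a general point of $\cI$, which proves the first statement. In particular, $H_1H_2\cdot\cB=2$. The Hodge index theorem then gives $aa'\le4$.
\end{proof}

\section{Proof of Theorem \ref{main}}

We first determine $\rho$, and then find the equations of $\cB$. We will use the following consequence of B\'ezout's theorem and Lemma \ref{curves}.
\begin{itemize}
\item[$(*)$] An irreducible surface of degree $O(1)$ which contains $(x,x^{(\rho)})$ for all $x\in A''$ is equal to $\cB$.
\end{itemize}
Indeed, otherwise its intersection with $\cB$ projects into a plane curve of degree $O(1)$, and such a curve contains only $O(d)$ points of $A'$.

\subsection{The Frobenius symmetry}

\begin{prop}\label{square}
The number $q$ is a square, $\rho=\sigma$, and $\cB$ is invariant under $(x,b)\mapsto(b^{(\sigma)},x^{(\sigma)})$. In particular, $a=a'\in\{1,2\}$.
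\end{prop}

\begin{proof}
The diagonal has multidegree $(1,1,1)$, so $\rho\ne1$ by $(*)$. Thus $\rho\ge3$.

Suppose $\cB$ contains the curve $\{(x,x^{(\rho)}):x\in C\}$, where $C$ is an irreducible plane curve of degree $j$. This curve has $H_2$-degree $\rho j$. But it is a component of the pullback of $C$ to $\cB$, which has $H_2$-degree $2j$, a contradiction. So $\cB$ meets the graph of $x\mapsto x^{(\rho)}$ in a finite set. The graph has multidegree $(1,\rho,\rho^2)$, and hence
\[
c_1q\le a\rho^2+2\rho+a'.
\]

Put $\rho'=q/\rho$. If $x$ is rational and $b=x^{(\rho)}$, then $x=b^{(\rho')}$. Exchanging the two factors therefore exchanges $\rho$ and $\rho'$, and gives $c_1q\le a'\rho'^2+2\rho'+a$. So $\rho/\rho'$ and $\rho'/\rho$ are both $O(1)$. By this symmetry, to prove that $\rho=\rho'$ we may assume that $e=\rho/\rho'\ge1$.

Consider the surfaces
\[
\cB_1=\{(b^{(\rho')},x^{(\rho')}):(x,b)\in\cB\},\qquad
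\cB_2=\{(x,y^{(e)}):(x,y)\in\cB_1\}.
\]
The multidegree of $\cB_1$ is $(a',2,a)$. That of $\cB_2$ is $(a',2e,ae^2)/\delta$, where $\delta$ is the degree of the purely inseparable map $\cB_1\to\cB_2$. For $x\in A''$, we have $(x,x^{(\rho')})\in\cB_1$, and so $(x,x^{(\rho)})\in\cB_2$. Thus $\cB_2=\cB$ by $(*)$. If $e=1$, we are done.

Suppose $e>1$. Comparing multidegrees gives $\delta=e$ and $a'=ae$. Since $aa'\le4$, we get $a=1$ and $a'=e=3$. So $\cB$ is the graph of a rational map $\varphi:\PP^2\dashrightarrow\PP^2$ given by quadratic forms. The first projection of $\cB_1$ is purely inseparable of degree $3$, and hence so is $\varphi$. Thus $\varphi$ is injective on an open set, and its differential is everywhere singular.

Take a line through a general point in a direction killed by the differential. The restriction of $\varphi$ to this line is nonconstant of degree at most $2$, and it is not an embedding. It is therefore a double cover of a line, separable because $p$ is odd. This contradicts injectivity.
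\end{proof}

\subsection{Hermitian equations}

\begin{prop}\label{herm}
We have $a=a'=1$, and there is a Kestenband arc $\cK$ containing every rational point $x$ with $(x,x^{(\sigma)})\in\cB$.
\end{prop}

\begin{proof}
Let $\mathcal M$ be the space of matrices $M$ over $\overline{\F}_q$ such that $b\cdot Mx=0$ on $\cB$. We first show that $\dim\mathcal M\ge3-a$.

We work on the normalization of $\cB$, where $H_1+H_2$ is ample. Let $C,C'$ be two general curves from Proposition \ref{bounded}. Each is isomorphic to a smooth conic. They meet in $a$ distinct points, since $a\le2$ makes $\pi_1$ separable. The class $H_1+H_2$ has degree $a+2$ on each of them. So vanishing on $C$ imposes at most $a+3$ conditions on a bilinear form, and vanishing on $C'$ at most $3$ more. The bilinear forms vanishing on $C\cup C'$ thus form a space of dimension at least $3-a$.

If all of them vanish on $\cB$, the claim is proved. Otherwise $H_2-H_1$ is linearly equivalent to an effective divisor. Its degree with respect to $H_1+H_2$ is $a'-a=0$, so $H_1\sim H_2$ and $a=2$. Restricting to $C$ gives $h^0(H_1)\le1+3=4$. The linear forms in $x$ and the linear forms in $b$ give two $3$-dimensional subspaces of $H^0(H_1)$, which must share a $2$-dimensional subspace. This yields a nontrivial relation $u_1(x)v_2(b)=u_2(x)v_1(b)$ on $\cB$, with $u_i,v_i$ linear. So the claim holds in this case too.

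By Proposition \ref{square}, the $\sigma$-semilinear bijection $M\mapsto(M^{(\sigma)})^T$ preserves $\mathcal M$. By Lang's theorem, $\mathcal M$ has a basis of fixed vectors, that is, of Hermitian matrices. The rational zeros of a nonzero singular Hermitian form lie on at most $\sigma+1$ lines, which contain at most $2(\sigma+1)<|A''|$ points of $A$. So every nonzero Hermitian matrix in $\mathcal M$ is nonsingular.

It follows that $\cB$ lies in a threefold $b\cdot Mx=0$ with $M$ nonsingular. This is the flag variety of the plane, on which $H_1^2-H_1H_2+H_2^2=0$. Hence $a+a'=2$. Therefore $a=1$ and $\dim\mathcal M\ge2$, and two independent Hermitian matrices in $\mathcal M$ define the required arc.
\end{proof}

So far only $A''$ is known to lie in $\cK$. It remains to recover the rest of $A$.

\begin{proof}[Proof of Theorem~\ref{main}]
Since $\cB$ has multidegree $(1,2,1)$, it is the closure of a graph $x=\alpha(b)$, where $\alpha$ is a triple of quadratic forms without a common factor. The map $\cI\to\cJ$ is surjective. So, by continuity, for all $(P,b)\in\cJ$ the vector $\alpha(b)$ satisfies the equation of $L_P$.

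Let $x\in A'$, and choose distinct $P,P'\in E_x$. Then $L_P\cap L_{P'}=\{x\}$, so by \eqref{rho} the vector $\alpha(x^{(\sigma)})$ is a multiple of $x$. The entries of $\alpha$ have at most four common zeros. Thus $(x,x^{(\sigma)})\in\cB$ for all but at most four points $x\in A'$. By Proposition \ref{herm} and Lemma \ref{component},
\[
|\cK\setminus A|\le q-(n-8t-4)=9t+2.
\]
Suppose $z\in A\setminus\cK$. By Lemma \ref{kprop}, at least $(q-3\sigma-1)/2$ lines through $z$ contain two points of $\cK$. Each of them contains a point of $\cK\setminus A$, which is impossible because $t/q$ is small. So $A\subset\cK$.
\end{proof}

\section{Proof of Theorem \ref{mds}}

Projecting an arc of $PG(k-1,q)$ from one of its points gives an arc of $PG(k-2,q)$ with one point fewer. We first deal with Kestenband arcs when $k=4$.

\subsection{Arcs in three-dimensional space}
Let $\cA\subset PG(3,q)$ be an arc. We call $u\in\cA$ {\em exceptional} if the projection of $\cA$ from $u$ is contained in a Kestenband arc.

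\begin{prop}\label{space}
If $q$ is a sufficiently large odd square and $|\cA|\ge q/2$, then at least two points of $\cA$ are not exceptional.
\end{prop}

\begin{proof}
Suppose that all but at most one of the points are exceptional. By Lemma \ref{kprop}, a cone of degree $O(1)$ with an exceptional vertex contains $O(\sigma)$ points of $\cA$. The same then holds for any curve of degree $O(1)$.

Let $u,v$ be exceptional. Choose rational coordinates with $u=(0,0,0,1)$ and $v=(0,0,1,0)$. The projection from $u$ has coordinates $X_0,X_1,X_2$ and contains $\bar v=(0,0,1)$. Let $Q_0,Q_1$ be the first two entries of the map $\beta$ in \eqref{cremona} for this projection. By Section 2.2, they span the pencil of conics through $e_1,e_2,e_3,\bar v$, and they have no other common zero.

The projection from $v$ gives forms $Q_0',Q_1'$ in $X_0,X_1,X_3$ in the same way. At a point of $\cA\setminus\{u,v\}$, both $(Q_0,Q_1)$ and $(Q_0',Q_1')$ are multiples of $(X_0^\sigma,X_1^\sigma)$. So the quartic
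\[
G=Q_0Q_1'-Q_1Q_0'
\]
vanishes on $\cA$. It has degree at most $1$ in each of $X_2$ and $X_3$. The coefficient of $X_3$ is $Q_0\ell_1-Q_1\ell_0$, where the linear form $\ell_i(X_0,X_1)$ is the coefficient of $X_3$ in $Q_i'$. We have $(\ell_0,\ell_1)\ne(0,0)$, since $Q_0',Q_1'$ have exactly four common zeros. As $Q_0,Q_1$ are coprime, $G\ne0$.

An irreducible factor of $G$ which does not involve both $X_2$ and $X_3$ defines a cone with vertex $u$ or $v$. Hence there is a unique irreducible factor $S$ involving both variables, and it vanishes at all but $O(\sigma)$ points of $\cA$. Two distinct irreducible surfaces of degree at most $4$ share only $O(\sigma)$ points of $\cA$. So the surface $S=0$ does not depend on $u,v$, and it is defined over $\F_q$.

Since $S$ has degree $1$ in $X_3$, it has multiplicity $\deg S-1$ at $u$, and thus at every exceptional point. The singular points of $S=0$ lie on a curve of degree $O(1)$, so $\deg S\le2$. A plane contains at most three points of $\cA$, so $\deg S=2$.

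Write $S=X_3T+U$ with $T,U$ forms in $X_0,X_1,X_2$. Then $T=0$ is the tangent plane at $u$, and we may assume that $v$ was chosen outside it. Since $G/S$ does not involve $X_3$,
\[
T\mid Q_0\ell_1-Q_1\ell_0.
\]
In the projection from $u$, the rational line $T=0$ avoids $e_1,e_2,e_3$ and $\bar v$. On this line, $X_0,X_1$ are coordinates and $Q_0,Q_1$ are coprime binary quadratic forms. The identity $Q_0\ell_1=Q_1\ell_0$ then forces $\ell_0=\ell_1=0$, a contradiction.
\end{proof}

\subsection{Higher dimensions}
We use a standard criterion; see \cite{KM,RL}. Let $\cA\subset PG(k-1,q)$ be an arc with at least $k+2$ points, and take any $k$ of its points as the coordinate points. Every other point $x\in\cA$ has nonzero coordinates. Let $N$ be the matrix with rows $(x_1^{-1},\dots,x_k^{-1})$. All its $2\times2$ minors are nonzero, because $\cA$ is an arc.

The normal rational curves through the coordinate points are exactly the curves $x_i=(\lambda_is+\mu_is')^{-1}$, where $(s:s')$ is the parameter and the points $(\lambda_i:\mu_i)$ are distinct. So $\cA$ lies on a normal rational curve if and only if $N$ has rank $2$. Projecting from a coordinate point deletes a column of $N$.

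\begin{proof}[Proof of Theorem~\ref{mds}]
Take $c$ as in Theorem \ref{main}, and small enough that Proposition \ref{space} holds for $q>c^{-3/2}$.

First let $k=4$. Each plane projection of the arc has more than $q+1-cq^{2/3}$ points. If $q\le c^{-3/2}$, they are all conics by Segre's theorem. Otherwise, Theorem \ref{main} and Proposition \ref{space} show that at least two of them lie on conics. Take the two centres as the third and fourth coordinate points. Then the last two columns of $N$ both lie in the span of the first two. So the arc lies on a twisted cubic, and all of its plane projections lie on conics.

Now let $k\ge4$ be arbitrary. The projection from any $k-4$ points of the arc is an arc in $PG(3,q)$ with more than $q+2-cq^{2/3}$ points. By the previous case, the projection from any $k-3$ points lies on a conic. Hence any three columns of $N$ are dependent, and $N$ has rank $2$.
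\end{proof}

\end{document}
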